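\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Dimension-free Schauder estimates for the polar factorization on spheres and homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of McCann, every diffeomorphism of a compact Riemannian manifold is a volume preserving map followed by an optimal transportation map. Even on the sphere, the optimal factor is known explicitly only in very symmetric cases.

We prove that on the sphere $S^n$ of radius $\sqrt n$ the optimal map between two measures with $\alpha$-H\"older log-densities is a $C^{1,\alpha}$ diffeomorphism, with bounds that depend on $\alpha$ and on the H\"older seminorms but not on $n$. The same bounds hold on all homogeneous spaces of compact simple Lie groups and on Gaussian space. In particular, Caffarelli's Schauder theory for optimal maps extends to infinite dimension. The main tool is a maximum principle for four points of a geodesic.
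\end{abstract}

\section{Introduction}

\noindent\textbf{Polar factorization and its regularity. }Let $M$ be a compact connected Riemannian manifold with distance $d$, and let $\mu,\nu$ be measures on $M$ of equal finite mass. A map $T$ with $T_\#\mu=\nu$ is \emph{optimal} if it gives the least value to $\int d(x,T(x))^2\,d\mu$ among all such maps. McCann \cite{McCann}, extending work of Brenier \cite{Brenier}, showed that a diffeomorphism $S$ of $M$ can be written as $S=T\circ U$, where $U$ preserves the volume and $T$ is optimal between $\vol$ and $S_\#\vol$.

Godoy and Salvai \cite{GS} found this factorization for the conformal maps of the sphere, and for the projective maps whose positive part has at most two eigenvalues. They showed that with three eigenvalues the natural candidate is no longer optimal. In the absence of a formula, one wants to know how $T$ is controlled by the two measures.

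There are two kinds of answers. The first one is the regularity theory that starts with Caffarelli's Schauder estimate \cite{Caf90}: H\"older densities give a $C^{1,\alpha}$ map. See \cite{Loeper,LTW,FKM} for spheres and their products, and \cite{OpenAI} for H\"older continuity of $T$ under the weak Ma--Trudinger--Wang condition. The constants of this theory depend on the dimension, as do its basic tools. The second one starts with Caffarelli's contraction theorem \cite{Caf00}. Its bounds are independent of the dimension, but they concern the Lipschitz constant of $T$. We show that the dimension can be removed from the Schauder estimate itself.

\bigskip

\noindent\textbf{Spheres and homogeneous spaces. }Let $0<\alpha<1$. For a function $F$ on $M$ we put
\[
[F]_\alpha=\sup\{|F(x)-F(y)|/d(x,y)^\alpha \mid 0<d(x,y)\le1\}.
\]
For a field of endomorphisms, such as the Hessian $\nabla^2u$, the seminorm is defined in the same way, using the operator norm and parallel transport along geodesics of length at most one.

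Let $G$ be a compact connected Lie group with simple Lie algebra. We endow it with the bi-invariant metric whose Ricci curvature is one, that is, $-\frac14$ times the Killing form. For a closed subgroup $K$, we call $G/K$ with the quotient metric a \emph{standard space}. Up to scale, this class contains the spheres, the Grassmann, Stiefel and flag manifolds, and all irreducible symmetric spaces of compact type.

\begin{theorem}\label{main}
Given $0<\alpha<1$ and $L>0$ there is a constant $C=C(\alpha,L)$ with the following property. Let $M$ be the sphere $S^n$ of radius $\sqrt n$, for any $n\ge2$, or any standard space. Let $\mu=e^{-F_0}\vol$ and $\nu=e^{-F_1}\vol$ have the same mass, with $[F_0]_\alpha+[F_1]_\alpha\le L$. Then the optimal map between $\mu$ and $\nu$ is a $C^{1,\alpha}$ diffeomorphism $T=\Exp(\nabla u)$, both $T$ and $T^{-1}$ are $C$-Lipschitz, and
\begin{equation}\label{bounds}
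|\nabla u|\le C,\qquad C^{-1}I\le I+\nabla^2u\le CI,\qquad[\nabla^2u]_\alpha\le C.
\end{equation}
In particular, this holds for the optimal factor of any diffeomorphism $S$ of $M$ with $[\log|\det dS^{-1}|]_\alpha\le L$.
\end{theorem}

The radius $\sqrt n$ is the one for which the Ricci curvature is of order one. The oscillation of $F_0$ and $F_1$ is allowed to grow with the dimension. The exponent $\alpha$ in (\ref{bounds}) cannot be improved, because $\log\det dT=F_1\circ T-F_0$.

\bigskip

\noindent\textbf{Gaussian measures. }Let $\mathcal G_n$ be the standard Gaussian measure on $\mathbb R^n$, and let $\mathcal G$ be the product measure $\mathcal G_1^{\mathbb N}$ on $\mathbb R^{\mathbb N}$. On the latter space the cost is $|x-y|^2_{\ell^2}\in[0,\infty]$.

\begin{theorem}\label{gauss}
Let $C$ be as in Theorem \ref{main}.

\emph{(a)} If $e^{-F_0}\mathcal G_n$ and $e^{-F_1}\mathcal G_n$ are probability measures with $[F_0]_\alpha+[F_1]_\alpha\le L$, then the optimal map between them is $x\mapsto x+\nabla u(x)$, where $u$ satisfies \emph{(\ref{bounds})}.

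\emph{(b)} Let $e^{-F}\mathcal G$ be a probability measure, where $F$ is Borel and $|F(x+v)-F(x)|\le L|v|^\alpha$ for all $x\in\mathbb R^{\mathbb N}$ and all $v$ in the unit ball of $\ell^2$. Then the optimal map between $\mathcal G$ and $e^{-F}\mathcal G$ has a version $x\mapsto x+\xi(x)$ such that, for almost every $x$, the map $v\mapsto v+\xi(x+v)$ is a diffeomorphism of $\ell^2$. Its Fr\'echet derivative is self adjoint, lies between $C^{-1}I$ and $CI$, and has $\alpha$-H\"older seminorm at most $C$.
\end{theorem}

We do not know whether the higher derivatives of $T$ admit similar bounds. The question in \cite{GS} of a closed formula for projective maps also remains open.

\bigskip

The proofs run as follows. We lift the problem to $G$, where the potential $u$ solves a concave equation of Monge--Amp\`ere type, $\log\det w=f$. Then we apply the maximum principle to divided differences of $u$ along geodesics, letting both the geodesic and the points on it vary. Two points bound the gradient and three points bound the Hessian.

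The main step uses four points. We maximize the quotient of a third divided difference by a power of a second one. The four points enter with alternating signs, so concavity of $\log\det$ does not apply. However, there are exactly two points of negative sign, and a Jacobi field can be prescribed at two points. Together with the resolvent formula for the logarithm, this controls all the directions transversal to the geodesic with no loss in the dimension. Sliding the points along the geodesic then gives a strict gain, which absorbs the oscillation of $f$.

\bigskip

The closest earlier results are the following. Fathi, Mikulincer and Shenfeld \cite{FMS} found dimension-free Lipschitz bounds for a non-optimal transport map onto log-Lipschitz perturbations of Gaussian measures and of spheres. Their conjecture that the optimal map has such a bound in the Gaussian case was proved by Gw\'o\'zd\'z \cite{Gwozdz}; see also \cite{GozSyl}, and \cite{GeSerres} for nearly spherical manifolds. Theorem \ref{gauss}(a) assumes less than this and bounds the H\"older seminorm of the derivative as well, although our constant is not explicit. In infinite dimension, Sobolev regularity of optimal maps is proved in \cite{BK,FN}, and Schauder estimates for linear equations in \cite{CDP}.

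Maximum principles for several points are due to Ishii and Lions \cite{IL}, Andrews and Clutterbuck \cite{AC} and others. Second differences of the potential are used in \cite{Caf00}, and their asymmetric version in \cite{GozSyl}. Our four point quotient is a finite difference relative of Calabi's third order invariant \cite{Calabi}, which was applied to optimal transport with smooth data in \cite{Kol}.

\section{Preliminaries}

We use two known results on existence and uniqueness, from \cite{McCann} and \cite{FU}.

\begin{theorem}[McCann]\label{McCann}
If $M$ is compact and $\mu$ is absolutely continuous, an optimal map between $\mu$ and $\nu$ exists and is unique up to a $\mu$-null set.
\end{theorem}

\begin{theorem}[Feyel--\"Ust\"unel]\label{FU}
Let $\nu\ll\mathcal G$ be a probability measure which has a coupling of finite cost with $\mathcal G$. Then the coupling of least cost is unique and is induced by a map.
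\end{theorem}

From now on $C$ and $c$ denote positive constants that depend only on $\alpha$ and $L$ and may change from line to line. We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms. We denote by $[s_0,\dots,s_j]\phi$ the divided differences of a smooth function $\phi$. They are smooth symmetric functions of the nodes, and $[s_0,s_1,s_2]\phi$ is an average of $\phi''/2$.

\bigskip

\noindent\textbf{The equation on a compact group. }Unless we say otherwise, the tangent spaces of $G$ are identified with the Lie algebra $\mathfrak g$ by left translation. The geodesics are the curves $xe^{sm}$, parallel transport along them is $e^{-\frac s2\ad m}$, and $\exp:\mathfrak g\to G$ is $1$-Lipschitz. The curvature tensor $R(X,Y)Z=-\frac14[[X,Y],Z]$ is parallel, and the Jacobi operator is $R_X=-\frac14(\ad X)^2\ge0$. With our normalization,
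\begin{equation}\label{ad}
\|\ad X\|_2=2|X|,\qquad \tr R_X=|X|^2,\qquad\|R_X\|\le|X|^2/\rank G .
\end{equation}
The last inequality holds because the squared Killing length of a long root is the inverse of the dual Coxeter number, and this number exceeds the rank.

On the convex set $\mathcal U=\{\xi\in\mathfrak g\mid\|\ad\xi\|<2\pi\}$ we define
\[
A(\xi)=\sqrt{R_\xi}\cot\sqrt{R_\xi},\qquad B(\xi)=\frac{\sin\sqrt{R_\xi}}{\sqrt{R_\xi}},\qquad\Theta(\xi)=-\log\det B(\xi).
\]
Then $A\le I$ and $0<B\le I$. The concavity of $A$ in the next lemma expresses the known nonnegativity of the cross-curvature of $G$ (see \cite{KM,LPZ}).

\begin{lemma}\label{convex}
The matrix function $A$ is concave and $\Theta$ is convex on $\mathcal U$.
\end{lemma}

\begin{proof}
The Hermitian operators $Z_j^\pm=I\pm\frac{i}{2\pi j}\ad\xi$, $j\ge1$, are positive and depend affinely on $\xi$. Euler's expansions of the cotangent and the sine give
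\[
A=I-\sum_{j}\big((Z_j^+)^{-1}+(Z_j^-)^{-1}-2I\big),\qquad\Theta=-\sum_{j}\big(\log\det Z_j^++\log\det Z_j^-\big).
\]
Both $Z\mapsto Z^{-1}$ and $-\log\det$ are convex on positive operators.
\end{proof}

For a smooth function $u$ on $G$ we write
\[
\xi=\nabla u,\qquad H=\nabla^2u,\qquad w=H+A(\xi),\qquad T(x)=xe^{\xi(x)}.
\]
We call $u$ \emph{admissible} if $\xi\in\mathcal U$ and $w>0$ everywhere. In this case $H>-I$. Solving the Jacobi equation we get
\begin{equation}\label{dT}
dT=e^{-\frac12\ad\xi}B(\xi)\,w .
\end{equation}
By a \emph{solution} we mean an admissible $u$ such that
\begin{equation}\label{MA}
\log\det w=\Theta(\xi)+F_1\circ T-F_0
\end{equation}
for some smooth $F_0,F_1$ with $[F_0]_\alpha+[F_1]_\alpha\le L$. By (\ref{dT}), this equation says that $\log\det dT=F_1\circ T-F_0$.

\begin{proposition}\label{optimal}
If $u$ is admissible, then $T$ is a diffeomorphism. Its inverse is the map associated with an admissible function $u^*$, and
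\begin{equation}\label{dual}
u(x)+u^*(y)+\tfrac12d(x,y)^2\ge0,\quad\text{with equality if }y=T(x).
\end{equation}
If $u$ is a solution, so is $u^*$, with $F_0$ and $F_1$ interchanged.
\end{proposition}

\begin{proof}
For $0\le t\le1$ we have $tH+A(t\xi)\ge tw+(1-t)I>0$ by Lemma \ref{convex}. Hence $T_t(x)=xe^{t\xi(x)}$ is a local diffeomorphism. Being a covering map homotopic to the identity, it is a diffeomorphism. By the method of characteristics, the formula $u_t(T_tx)=u(x)+\frac t2|\xi(x)|^2$ defines a smooth solution of $\partial_tu_t+\frac12|\nabla u_t|^2=0$, with $\nabla u_t(T_tx)=\xi(x)$. Integrating along a shortest geodesic from $x$ to $y$ gives $u_1(y)-u(x)\le\frac12d(x,y)^2$. For $y=T(x)$ equality holds, since $d(x,Tx)\le|\xi(x)|$.

So $u^*=-u_1$ satisfies (\ref{dual}), and its associated map is $T^{-1}$. Applying (\ref{dT}) to both maps we find
\begin{equation}\label{wstar}
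w^*\circ T=Qw^{-1}Q^t,\qquad Q=e^{-\frac12\ad\xi}B(\xi)^{-1}.
\end{equation}
Thus $u^*$ is admissible. The last assertion follows from $\det dT\cdot(\det dT^{-1})\circ T=1$.
\end{proof}

\bigskip

\noindent\textbf{Bounds for the first two derivatives. }The first bound uses the concavity of the logarithm of the Jacobian along geodesics, as in \cite{CMS}.

\begin{proposition}\label{gradient}
Every solution satisfies $|\xi|\le2L+2$.
\end{proposition}

\begin{proof}
Let $\ell=2L+1$. We claim that
\begin{equation}\label{twopoint}
u(y)-u(x)-\ell\,d(x,y)\le\tfrac12 .
\end{equation}
This suffices, since $H>-I$ gives $u(xe^m)-u(x)\ge\langle\xi(x),m\rangle-\frac12$ for every unit vector $m$.

Suppose that the left hand side of (\ref{twopoint}) has a positive maximum at $(x,y)$. Let $\gamma$ be a unit speed geodesic with $\gamma(0)=x$ and $\gamma(r)=y$, where $r=d(x,y)>0$. We work in a parallel frame along $\gamma$ and denote by $\mathcal I_a^b$ the index form on $[a,b]$. The first variation of length shows that $\xi=\ell\gamma'$ at $x$ and at $y$. Hence $T(x)=\gamma(\ell)$ and $T(y)=\gamma(r+\ell)$. The second variation gives, for every vector field $Y$ along $\gamma$,
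\begin{equation}\label{index}
\langle H_yY(r),Y(r)\rangle\le\langle H_xY(0),Y(0)\rangle+\ell\,\mathcal I_0^r(Y).
\end{equation}
If $Y(r+\ell)=0$, then $\ell\,\mathcal I_r^{r+\ell}(Y)\ge\langle A(\xi_y)Y(r),Y(r)\rangle$, because $\xi_y\in\mathcal U$. Since $w_y>0$, the form $\langle H_xY(0),Y(0)\rangle+\ell\,\mathcal I_0^{r+\ell}(Y)$ is nonnegative on such fields.

Let $J$ be the matrix Jacobi field with $J(0)=I$ and $J'(0)=H_x/\ell$. It is invertible on $[0,r+\ell)$, for otherwise a broken Jacobi field would minimize that form. Taking $Y=Jz$ in (\ref{index}) we get $H_y\le\ell J'J^{-1}(r)$. Moreover,
\[
dT_x=J(\ell),\qquad J(r+\ell)J(r)^{-1}=B(\xi_y)\big(A(\xi_y)+\ell J'J^{-1}(r)\big),
\]
and the determinant of the last matrix is at least $\det dT_y>0$. The function $j=\log\det J$ satisfies $j''=-\tr(J'J^{-1})^2-1\le-1$, as $J'J^{-1}$ is symmetric. Therefore
\[
\log\det dT_y-\log\det dT_x\le j(r+\ell)-j(r)-j(\ell)+j(0)\le-r\ell .
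\]
If $r\ge1$, the left hand side is at least $-2Lr$, by (\ref{MA}) and $d(Tx,Ty)\le r$. This is impossible, so $r<1$. Finally, $\phi(s)=u(\gamma(s))-\ell s$ has $\phi'(r)=0$ and $\phi''\ge-1$. Thus $\phi(r)-\phi(0)\le r^2/2$, which proves (\ref{twopoint}).
\end{proof}

With each nonconstant geodesic $\gamma$ we associate the strictly convex function
\begin{equation}\label{phi}
\varphi(s)=u(\gamma(s))+\tfrac12|\gamma'|^2s^2 .
\end{equation}

\begin{proposition}\label{hessian}
There is $\Lambda=\Lambda(\alpha,L)\ge1$ such that every solution satisfies
\[
\Lambda^{-1}I\le w\le H+I\le\Lambda I\qquad\text{and}\qquad B(\xi)\ge\Lambda^{-1}I.
\]
The maps $T$ and $T^{-1}$ are $\Lambda$-Lipschitz.
\end{proposition}

\begin{proof}
It is enough to prove $H+I\le\Lambda I$. Indeed, this applies to $u^*$ as well. Then (\ref{dT}) gives the Lipschitz bounds, and (\ref{wstar}) gives $\Lambda^{-1}I\le w^{-1}\le\Lambda B^2\le\Lambda I$.

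For a constant $\kappa>0$ to be chosen, consider the increasing convex function
\[
\tau(p)=p\exp\int_0^p\frac{e^{\kappa q^\alpha}-1}{q}\,dq .
\]
Given a unit speed geodesic and $s_0\le s_1\le s_2$ with $r=s_2-s_0\le1$, let $p=r\,[s_0,s_1,s_2]\varphi$. This is the difference of the slopes of two consecutive chords of $\varphi$, so $0\le p\le C$ by Proposition \ref{gradient}. The quotient $\tau(p)/r$ extends continuously to $r=0$ with value $\varphi''/2$. Let $N$ be its maximum. We have to show that $N\le C$.

Since $\tau(p)\ge p(1+\kappa p^\alpha)$ and $\alpha<1$, the maximum is attained with $r>0$. If $r=1$ there, then $N\le\tau(C)$. If $p\le r$, then $N\le\tau(1)$. We assume $r<1$ and $r<p$, and reach a contradiction for large $\kappa$.

Let $\chi(r)=\tau^{-1}(Nr)$. This function is concave and satisfies
\begin{equation}\label{chi}
\chi/(r\chi')=e^{\kappa\chi^\alpha}>1 .
\end{equation}
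We have $[s_0,s_1,s_2]\varphi\le\chi(r)/r$ always, with equality at the maximum. There the three nodes are distinct: separating two equal nodes symmetrically does not change the left hand side to first order, while $(\chi/r)'<0$.

First we move one node at a time. Near $s_1$, the function $\varphi$ lies above its chord through $s_0,s_2$ plus $(s-s_0)(s-s_2)\chi(r)/r$. Near $s_2$, it lies below the extension of its chord through $s_0,s_1$ plus $(s-s_1)\chi(s-s_0)$. The situation near $s_0$ is symmetric. In each case equality holds at the node, and hence
\begin{equation}\label{three}
\varphi''(s_1)\ge2\chi/r,\qquad\varphi''(s_0),\ \varphi''(s_2)\le2\chi',\qquad\varphi'(s_2)-\varphi'(s_0)=\chi+r\chi' .
\end{equation}

Next we move the geodesic. We may suppose that $s_1=0$ and $\gamma(s)=xe^{sm}$. A subscript $i$ means evaluation at $\gamma(s_i)$, and a bar means the average over $i=0,2$ with weights $s_2/r$ and $-s_0/r$. Right translations of $\gamma$ are again unit speed geodesics, so maximality gives $\xi_1=\bar\xi$ and $H_1\ge\bar H$. By Lemma \ref{convex}, $w_1-\bar w\ge H_1-\bar H\ge0$. Using $A\le I$, (\ref{three}) and (\ref{chi}),
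\[
\frac{\det w_1}{\det\bar w}\ge1+\frac{\langle(w_1-\bar w)m,m\rangle}{\langle\bar wm,m\rangle}\ge\frac{\varphi''(s_1)}{\overline{\varphi''}}\ge e^{\kappa p^\alpha}.
\]
The concavity of $\log\det$, the convexity of $\Theta$ and (\ref{MA}) now yield
\begin{equation}\label{osc}
\kappa p^\alpha\le(F_1\circ T-F_0)_1-\overline{F_1\circ T-F_0}.
\end{equation}

Finally we rotate $m$, keeping $x$ fixed. Since $\|d\exp_{sm}-I\|\le|s|$, the first order condition shows that the component of $\xi_2-\xi_0$ orthogonal to $m$ has norm at most $r\max|\xi|$. Its component along $m$ is $\chi+r\chi'-r$, by (\ref{three}). So $|\xi_2-\xi_0|\le Cp$. Therefore the three points $\gamma(s_i)$ are within distance $Cp$ of each other, and so are their images under $T$. As $p\le C$, the right hand side of (\ref{osc}) is at most $Cp^\alpha$, with $C$ independent of $\kappa$. We get a contradiction by choosing $\kappa>C$.
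\end{proof}

The next lemma is the reason why the curvature terms do not grow with the dimension.

\begin{lemma}\label{trace}
For every solution, $\|I-A(\xi)\|_1\le C$ and $\|I-A(\xi)\|\le C/\rank G$. In a parallel frame along a unit speed geodesic we have, for $|s|\le1$,
\[
\|A(\xi(s))-A(\xi(0))\|_1\le C|s|,\qquad|\log\det w(s)-\log\det w(0)|\le C|s|^\alpha .
\]
\end{lemma}

\begin{proof}
The bound $B\ge\Lambda^{-1}I$ gives $\|R_\xi\|\le r_0$ for a constant $r_0<\pi^2$. Both $I-A$ and $\log B$ are power series in $R_\xi$, with no constant term and radius of convergence $\pi^2$. If also $\|R_\eta\|\le r_0$, then by (\ref{ad})
\[
\|R_\xi^j-R_\eta^j\|_1\le jr_0^{j-1}\|R_\xi-R_\eta\|_1\le jr_0^{j-1}(|\xi|+|\eta|)|\xi-\eta| .
\]
We have $|\xi|\le C$ and $|\xi(s)-\xi(0)|\le\Lambda|s|$. Summing the series and using (\ref{ad}) we obtain the assertions on $A$, and that $\Theta(\xi)$ is $C$-Lipschitz. The last assertion follows from (\ref{MA}), since $T$ is $\Lambda$-Lipschitz.
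\end{proof}

\bigskip

\noindent\textbf{An identity for four positive matrices. }The following lemma will take the place of concavity. It is modelled on the variational description of the parallel sum of matrices \cite{AD}.

\begin{lemma}\label{matrix}
Let $\sigma_0<\sigma_1<\sigma_2<\sigma_3$ and $c_0,\dots,c_3$ be real numbers with $\sum c_i=\sum c_i\sigma_i=0$ and $\sum c_i\sigma_i^2=-\lambda$. Let $W_0,\dots,W_3$ be positive definite symmetric matrices. For $0<t\le1$ put $P_i=(I+t(W_i-I))^{-1}$, and define $Z_i=Z+\sigma_iZ'$ by the conditions $Z_0=P_0$, $Z_2=P_2$. Then for every orthogonal projection $\Pi$,
\begin{multline*}
\sum_ic_i\tr(\Pi\log W_i)=\int_0^1\Big(\sum_ic_i\tr(\Pi Z_iW_iZ_i\Pi)-\lambda\frac{1-t}{t}\|Z'\Pi\|_2^2\\
-\frac1t\sum_{i=1,3}c_i\|P_i^{-1/2}(Z_i-P_i)\Pi\|_2^2\Big)dt .
\end{multline*}
\end{lemma}

\begin{proof}
Completing the square, for any vectors $z$ and $y$ we have
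\[
\langle(W_i-I)P_iz,z\rangle=\langle W_iy,y\rangle-|y|^2+\frac1t|y-z|^2-\frac1t|P_i^{-1/2}(y-P_iz)|^2 .
\]
We take $y=Z_iz$, multiply by $c_i$ and add, observing that
\[
\sum c_i|Z_iz|^2=\sum c_i|Z_iz-z|^2=-\lambda|Z'z|^2 .
\]
Then we let $z$ run over an orthonormal basis of the image of $\Pi$, and we use that $\int_0^1(W_i-I)P_i\,dt=\log W_i$.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{main}]
For $n\ne3$, the standard space $SO(n+1)/SO(n)$ is the sphere of radius $\sqrt{(n-1)/2}$, and $SU(2)$ is the $3$-sphere of radius $\sqrt2$. These radii are within a factor $2$ of $\sqrt n$, and rescaling the metric does not change the optimal map. So it suffices to consider $M=G/K$. We lift $F_0$ and $F_1$ to right $K$-invariant functions on $G$. This does not increase their seminorms.

Suppose first that they are smooth. Consider the set of $t\in[0,1]$ for which
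\[
\log\det w=\Theta(\xi)+tF_1\circ T-tF_0+a
\]
holds for some $a\in\mathbb R$ and some admissible $K$-invariant $u$ of mean zero. It contains $0$. The linearization in $u$ is an elliptic operator without zeroth order term, which commutes with $K$. It has index zero and, by the maximum principle, its kernel consists of the constants and its image contains no nonzero constant. So the linearization in $(u,a)$ is invertible, and the set is open. It is closed by Propositions \ref{gradient} and \ref{hessian} and by Proposition \ref{holder} below, which gives $[H]_\alpha\le C$. Here we use that admissible solutions of class $C^{2,\alpha}$ are smooth. Hence there is a solution for $t=1$. It satisfies (\ref{bounds}) and (\ref{dual}), and $T$ transports the first normalized measure to the second one.

In the general case we smooth $F_0$ and $F_1$ by averaging their left translates. This preserves the $K$-invariance and the bound on the seminorms. Along a subsequence, the functions $u$ and $u^*$ converge in $C^2$, and all the properties above pass to the limit.

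The functions $u$ and $u^*$ are $K$-invariant, so their gradients are horizontal. Therefore $T$ and $T^{-1}$ descend to $\Lambda$-Lipschitz maps $\Exp(\nabla u)$ and $\Exp(\nabla u^*)$ of $M$, and the first one sends $\mu$ to $\nu$. The distance on $M$ is the distance between fibers, so (\ref{dual}) holds on $M$. Integrating it against $\mu$ along any competing map shows that $T$ is optimal. It is the only optimal map by Theorem \ref{McCann}.

The Hessian of $u$ on $M$ is the restriction of the form $H$ to horizontal vectors. By O'Neill's formula, the horizontal lift $z$ of a unit parallel field along a unit speed geodesic of $M$ has covariant derivative of norm at most $\frac12|[m,z]|\le1$, where $m$ is the lifted velocity. Hence (\ref{bounds}) also holds on $M$.
\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \ref{gauss}]
(a) For large $j$, let $\pi:S^j\to\mathbb R^n$ be the projection of the sphere of radius $\sqrt j$ onto the first $n$ coordinates. Let $u_j$ and $T_j$ be given by Theorem \ref{main} for the probability measures proportional to $e^{-F_i\circ\pi}\vol$. By uniqueness, $T_j$ commutes with the group $O(j+1-n)$ acting on the remaining coordinates. Since $|\nabla u_j|\le C$ is smaller than the injectivity radius, $u_j$ is invariant. So we can write $u_j=v_j\circ\pi$ and $\pi\circ T_j=t_j\circ\pi$.

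The gradient of $u_j$ is tangent to the totally geodesic sphere $S^j\cap\mathbb R^{n+1}$, which is the fixed set of $O(j-n)$. On a hemisphere of it, $\pi$ is a chart in which the metric converges smoothly on compact sets to the Euclidean one. Hence a subsequence of $v_j-v_j(0)$ converges in $C^2_{\rm loc}$ to a function $u$ satisfying (\ref{bounds}), and $t_j\to\mathrm{id}+\nabla u$ locally uniformly. The projected measures have densities proportional to $e^{-F_i(x)}(1-|x|^2/j)_+^{(j-n-1)/2}$, so they converge in total variation to $e^{-F_i}\mathcal G_n$. Thus $\mathrm{id}+\nabla u$ transports the first measure to the second one. It is the gradient of a convex function, so it is the optimal map \cite{Brenier}.

(b) Let $e^{-F_n}\mathcal G_n$ be the marginal of $\nu=e^{-F}\mathcal G$ on the first $n$ coordinates. Then $[F_n]_\alpha\le L$. Let $\xi_n$ be the displacement of the optimal map from $\mathcal G_n$ to this marginal, viewed as a map from $\mathbb R^{\mathbb N}$ to $\ell^2$. The map $\mathrm{id}+\xi_n$ sends $\mathcal G$ to $e^{-F_n}\mathcal G$, which tends to $\nu$ in total variation. Its cost is at most $C^2$ by (a), and, by projection, at most the cost of any coupling of $\mathcal G$ and $\nu$.

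By tightness, lower semicontinuity of the cost and Theorem \ref{FU}, the induced couplings converge weakly to the one induced by the optimal map $\mathrm{id}+\xi$. Hence each coordinate of $\xi_n$ converges in probability to that of $\xi$. Since $\int|\xi_n|^2d\mathcal G\le\int|\xi|^2d\mathcal G$, we get $\xi_n\to\xi$ in $L^2(\mathcal G;\ell^2)$, and almost everywhere along a subsequence.

Translations by $\ell^2$ preserve null sets. So for almost every $x$ the vectors $\xi_n(x+v)$ converge for all $v$ in a countable dense subset of $\ell^2$, and then for all $v\in\ell^2$, by the uniform Lipschitz bound. We take the limit as the version of $\xi$. By the uniform H\"older bound, the directional derivatives of the maps $v\mapsto v+\xi_n(x+v)$ are uniformly approximated by difference quotients, so they converge too. The limit map therefore has a Fr\'echet derivative with the stated properties. As this derivative is at least $C^{-1}I$, the map is a diffeomorphism.
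\end{proof}

\bigskip

It remains to prove the H\"older estimate for $H$ that was used for Theorem \ref{main}. We fix a solution $u$. For $0\le a\le b$ with $b>0$, and a smooth function $\phi$ with even and odd parts $\phi_+$ and $\phi_-$, let
\begin{align*}
D\phi&=[-b,-a,a,b]\phi=\frac{a\,\phi_-(b)-b\,\phi_-(a)}{ab(b^2-a^2)},\\
E\phi&=\tfrac12\big([-b,-a,a]\phi+[-a,a,b]\phi\big)=\frac{\phi_+(b)-\phi_+(a)}{b^2-a^2}.
\end{align*}
These extend to smooth functions of $(a,b)\in\mathbb R^2$, which are even in $a$ and symmetric in $a$ and $b$.

A \emph{configuration} is a triple $(\gamma,a,b)$, where $\gamma$ is a nonconstant geodesic. With $\varphi$ as in (\ref{phi}) we write $D=D\varphi$, $E=E\varphi$ and
\[
\varepsilon=\frac1{2\Lambda^2},\qquad\rho=b+\varepsilon a,\qquad k=\frac{\rho D}{E},\qquad h=\rho^2E .
\]
The numbers $k$ and $h$ do not change if we rescale the parameter of $\gamma$ together with $a$ and $b$. So we take $\gamma$ of unit speed, except when we vary it. Reversing $\gamma$ changes the sign of $k$. The numbers $E\pm bD$ are second divided differences of $\varphi$, so they lie in $[\frac1{2\Lambda},\frac\Lambda2]$. Hence
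\begin{equation}\label{size}
\tfrac1{2\Lambda}\le E\le\tfrac\Lambda2,\qquad b|D|/E\le1-2\varepsilon,\qquad|k|\le2,\qquad cb^2\le h\le Cb^2 .
\end{equation}

Given $k_0\ge0$ and $0<\beta<\frac12$, let $N$ be the supremum of $(k-k_0)h^{-\beta}$ over all configurations. If $N>0$ it is attained, by (\ref{size}) and because $k/b$ is bounded for the smooth function $u$. We say that a configuration where it is attained is a \emph{contact configuration} for $(k_0,\beta)$. Putting $\omega(h)=k_0+Nh^\beta$, we have
\begin{equation}\label{barrier}
D\le\Omega(E,\rho):=E\,\omega(\rho^2E)/\rho
\end{equation}
for all configurations, with equality at those of contact. There $k>0$, and $\delta=h\omega'(h)$ satisfies $0<\delta\le\beta k$ and $h^2|\omega''(h)|\le\delta$.

\begin{lemma}\label{contact}
Let $(\gamma,a,b)$ be a contact configuration with $b\le1$ and $\delta\le\varepsilon$. Identify the tangent spaces along $\gamma$ by parallel transport. Put $m=\gamma'$, $(s_0,\dots,s_3)=(-b,-a,a,b)$, $\sigma_i=s_i/b$, $w_i=w(s_i)$, $A_*=A(\xi(0))$ and
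\[
\vartheta=b+\max_{|s|\le b}\|H(s)-H(0)\| .
\]
Then $0<a<b$, and there are numbers $\Gamma\ge1$, $0<\lambda<1$ and $c_0,c_2<0<c_1,c_3$ with
\[
\sum c_i=\sum c_i\sigma_i=0,\qquad\sum c_i\sigma_i^2=-\lambda,\qquad\sum|c_i|\le C\Gamma,
\]
for which the following assertions hold.

\emph{(i)} $\sum c_i\log\det w_i\ge-C\Gamma b^\alpha$.

\emph{(ii)} $\sum c_i\langle w_im,m\rangle\le-\Gamma(ck-C\delta-Cb)$.

\emph{(iii)} If $(k_0,\beta)=(0,\alpha/2)$, then $\sum c_i\langle w_im,m\rangle\le-\Gamma(ck-Ck\vartheta-Cb)$.

\emph{(iv)} If $X,X'$ are matrices with operator norm at most $1$ and $X_i=X+\sigma_iX'$, then
\[
\sum c_i\tr(X_i^tw_iX_i)\le\lambda\tr\big(X'^t(I-A_*)X'\big)+C\delta\big(\vartheta^2+\|X'\|^2\big)+C\Gamma b .
\]
\end{lemma}

By homogeneity, (iv) also holds for matrices of norm at most $C$.

\begin{proof}
We have $\Omega_\rho=E(2\delta-k)/\rho^2<0$. If $a=0$, then $\partial_a(D-\Omega)=-\varepsilon\Omega_\rho>0$. If $a=b$, then $(\partial_b-\partial_a)(D-\Omega)=-(1-\varepsilon)\Omega_\rho>0$. Both contradict (\ref{barrier}). So $\theta=a/b$ lies in $(0,1)$, and we put $\Gamma=1/(\theta(1-\theta))$.

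Let $\lambda=b\,\Omega_E=b(k+\delta)/\rho$. By (\ref{size}), $0<\lambda\le1-\varepsilon$. We define the weights by
\[
\sum c_i\phi(s_i)=b^3\big(D\phi-\Omega_E\,E\phi\big)\quad\text{for all }\phi .
\]
Explicitly,
\[
(c_0,c_1,c_2,c_3)=\frac1{2(1-\theta^2)}\Big(-(1+\lambda),\ \frac{1+\lambda\theta}\theta,\ -\frac{1-\lambda\theta}\theta,\ 1-\lambda\Big).
\]
They have the stated properties, and (i) follows from Lemma \ref{trace}.

\smallskip

To prove (ii) and (iii) we vary $a$ and $b$. Consider the operator
\[
\mathcal L=\partial_a^2+\partial_b^2+\Big(\frac2a-\frac{4a}{b^2-a^2}\Big)\partial_a+\Big(\frac2b+\frac{4b}{b^2-a^2}\Big)\partial_b ,
\]
which is familiar from non-colliding Brownian motions \cite{KMcG}. The polynomials $ab(b^2-a^2)$ and $b^2-a^2$ are harmonic, so the formulas for $D$ and $E$ give
\[
\mathcal LD=D(\varphi''),\qquad\mathcal LE=E(\varphi'')+\frac2aE_a+\frac2bE_b .
\]
At the contact, $\mathcal L(D-\Omega)\le0$. This means that $\sum c_i\varphi''(s_i)\le b^3\mathcal M$, where
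\begin{multline*}
\mathcal M=\Omega_\rho\,\mathcal L\rho+\Omega_{\rho\rho}(1+\varepsilon^2)+\Omega_E\Big(\frac2aE_a+\frac2bE_b\Big)\\
+2\Omega_{E\rho}(\varepsilon E_a+E_b)+\Omega_{EE}(E_a^2+E_b^2).
\end{multline*}
By Lemma \ref{trace}, $\sum c_i\langle w_im,m\rangle\le\sum c_i\varphi''(s_i)+C\Gamma b$. So we have to estimate $\mathcal M$. We note that
\[
\mathcal L\rho=\frac{2\varepsilon}a+\frac2b+\frac{4(b-\varepsilon a)}{b^2-a^2}\ge\frac4b,\qquad\frac{c\Gamma}b\le\mathcal L\rho\le\frac{C\Gamma}b .
\]
Also, $E_a$ and $E_b$ are combinations of third divided differences of $\varphi$ whose extreme nodes are at distance $a+b$. Therefore $|E_a|+|E_b|\le C\vartheta/b\le C/b$.

In the case (iii) we have $\Omega=N\rho^{\alpha-1}E^{1+\alpha/2}$. The first two terms of $\mathcal M$ add up to
\[
-(1-\alpha)\frac{kE}{\rho^2}\Big(\mathcal L\rho-\frac{(2-\alpha)(1+\varepsilon^2)}\rho\Big)\le-\frac{c\Gamma k}{b^3},
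\]
since $(2-\alpha)(1+\varepsilon^2)\le\frac52$. The other three terms are at most $C\Gamma k\vartheta/b^3$. This proves (iii).

In the general case, the terms of $\mathcal M$ that contain $\omega'$ or $\omega''$ are bounded by $C\Gamma\delta/b^3$. The remaining ones add up to $k\mathcal M_0$, where $\mathcal M_0$ is the expression $\mathcal M$ for the function $E/\rho$ in place of $\Omega$. Substituting
\[
E_a=\frac{2aE-\varphi_+'(a)}{b^2-a^2},\qquad E_b=\frac{\varphi_+'(b)-2bE}{b^2-a^2},
\]
we obtain
\[
\mathcal M_0=\frac2{\rho^2}\left(\frac{\varepsilon a\,\varphi_+'(b)/b-b\,\varphi_+'(a)/a}{b^2-a^2}-E\Big(\frac\varepsilon a+\frac1b-\frac{1+\varepsilon^2}\rho\Big)\right).
\]
Now $\Lambda^{-1}\le\varphi_+'(s)/s\le\Lambda$. By the choice of $\varepsilon$, the numerator of the first fraction in the parenthesis is at most $-b/(2\Lambda)$. The factor that multiplies $E$ is at least $\varepsilon/(2a)$. Thus $\mathcal M_0\le-c\Gamma/b^3$, which proves (ii).

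\smallskip

To prove (iv) we vary the geodesic. Given vectors $v,v'$, let $\gamma_\tau$ be the geodesic that starts at $\Exp_{\gamma(0)}(\tau v)$ and whose initial velocity is the parallel transport of $m+\tau v'/b$ to that point. Let $V=\partial_\tau\gamma_\tau$ and $Y=\nabla_\tau\partial_\tau\gamma_\tau$ at $\tau=0$. Then
\[
V(s)=\cos(s\sqrt{R_m})\,v+\frac{\sin(s\sqrt{R_m})}{b\sqrt{R_m}}\,v' .
\]
Differentiating the Jacobi equation with respect to $\tau$, and using $\nabla R=0$ and the first Bianchi identity, we get
\begin{equation}\label{Y}
Y''+R_mY=4R(m,V)V',\qquad Y(0)=0,\qquad Y'(0)=R(m,v)v .
\end{equation}
The first two derivatives of $\varphi$ with respect to $\tau$ are
\[
\dot\varphi=\langle\xi,V\rangle+\frac{s^2}b\langle m,v'\rangle,\qquad\ddot\varphi=\langle HV,V\rangle+\langle\xi,Y\rangle+\frac{s^2}{b^2}|v'|^2 .
\]
Since $\Omega_{EE}\le C\delta/b$, the second order condition for (\ref{barrier}) gives
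\begin{equation}\label{second}
\sum c_i\big(\langle HV,V\rangle+\langle\xi,Y\rangle\big)(s_i)-\lambda|v'|^2\le C\delta\,(b\,E\dot\varphi)^2 .
\end{equation}
By the formula for $E$, the number $|b\,E\dot\varphi|$ is at most the oscillation on $[-b,b]$ of
\[
\partial_s\dot\varphi=\langle Hm,V\rangle+\langle\xi,V'\rangle+\frac{2s}b\langle m,v'\rangle .
\]
This oscillation is at most $C(\vartheta|v|+|v'|)$, because $|\xi(s)-\xi(0)|\le Cb$. Hence $b\,E\dot\varphi=\langle y,v\rangle+\langle y',v'\rangle$ for some vectors with $|y|\le C\vartheta$ and $|y'|\le C$.

We apply (\ref{second}) to $v=Xz_j$ and $v'=X'z_j$, where $\{z_j\}$ is an orthonormal basis, and we add over $j$. The sum of the right hand sides is
\[
C\delta\,|X^ty+X'^ty'|^2\le C\delta(\vartheta^2+\|X'\|^2).
\]
As $\tr R_m=1$, the matrix with columns $V_j(s_i)$ differs from $X_i$ by at most $Cb^2$ in trace norm. So $\sum_j\langle HV_j,V_j\rangle(s_i)$ differs from $\tr(X_i^tH(s_i)X_i)$ by at most $Cb^2$. For any matrices $P,Q$ and any unit vector $\zeta$, (\ref{ad}) gives
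\[
\Big|\sum_j\langle R(m,Pz_j)Qz_j,\zeta\rangle\Big|\le\tfrac14\|(\ad m)P\|_2\,\|(\ad\zeta)Q\|_2\le\|P\|\,\|Q\| .
\]
Thus, by (\ref{Y}), the field $\bar Y=\sum_jY_j$ satisfies $\bar Y(0)=0$, $|\bar Y'(0)|\le1$ and $|\bar Y''+R_m\bar Y|\le C/b$. It follows that $|\bar Y|\le Cb$ on $[-b,b]$. Altogether,
\[
\sum c_i\tr(X_i^tH(s_i)X_i)\le\lambda\|X'\|_2^2+C\delta(\vartheta^2+\|X'\|^2)+C\Gamma b .
\]
On the other hand, Lemma \ref{trace} gives
\[
\sum c_i\tr\big(X_i^tA(\xi(s_i))X_i\big)\le-\lambda\tr(X'^tA_*X')+C\Gamma b .
\]
The sum of the last two inequalities is (iv).
\end{proof}

We apply Lemma \ref{contact} twice. The first application shows that $k$ is small at small scales, and the second one gives the sharp rate.

\begin{lemma}\label{small}
For every $k_0>0$ there is $b_1=b_1(k_0,\alpha,L)>0$ such that $k\le2k_0$ for all configurations with $b\le b_1$.
\end{lemma}

\begin{proof}
We suppose first that $\rank G$ is larger than a constant, depending only on $\alpha$ and $L$, that will appear below. We claim that in the situation of Lemma \ref{contact}
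\begin{equation}\label{k4}
k^4\le C(\delta+b^\alpha).
\end{equation}
We use Lemma \ref{matrix} with $W_i=w_i$ and $\Pi=I$. Then $\Lambda^{-1}I\le P_i\le\Lambda I$ and
\[
Z'=\frac{P_2-P_0}{1+\theta}=\frac t{1+\theta}P_2(w_0-w_2)P_0 .
\]
So $\|Z\|,\|Z'\|\le C$, and $\|Z'\|_2$ lies between $ct\|w_0-w_2\|_2$ and $Ct\|w_0-w_2\|_2$. By (i) and (iv),
\[
c\int_0^1\sum_{i=1,3}c_i\|Z_i-P_i\|^2\frac{dt}t\le\lambda\int_0^1\Big(\|I-A_*\|-\frac{1-t}t\Big)\|Z'\|_2^2\,dt+C\delta+C\Gamma b^\alpha .
\]
The integral on the right is at most $(C\|I-A_*\|-c)\|w_0-w_2\|_2^2$. By Lemma \ref{trace}, this is nonpositive when the rank is large. Since $\sum c_iZ_i=0$, we have $\sum c_iP_i=\sum_{i=1,3}c_i(P_i-Z_i)$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{resolvent}
\int_0^1\Big\|\sum c_iP_i\Big\|^2\frac{dt}t\le C\Gamma^2(\delta+b^\alpha).
\end{equation}
By (ii), either $k\le C(\delta+b)$, in which case (\ref{k4}) is clear, or $\|\sum c_iw_i\|\ge c\Gamma k$. In the second case we use that $\|P_i-I+t(w_i-I)\|\le Ct^2$. It implies $\|\sum c_iP_i\|\ge c\Gamma kt$ for $t\le ck$. Then the left hand side of (\ref{resolvent}) is at least $c\Gamma^2k^4$, and (\ref{k4}) follows.

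Now we choose $\beta$ so small that $2\beta\le\varepsilon$ and $2C\beta\le k_0^4/2$, with $C$ as in (\ref{k4}). If the supremum $N$ for $(k_0,\beta)$ is not positive, there is nothing to prove. Otherwise, at a contact configuration we have $k>k_0$ and $\delta\le2\beta$. So either $b>1$ or, by (\ref{k4}), $b^\alpha\ge ck_0^4$. By (\ref{size}), $N$ is then bounded in terms of $k_0$, $\alpha$ and $L$. The lemma follows from $k\le k_0+Nh^\beta$.

There remain finitely many groups, whose list depends only on $\alpha$ and $L$. For them we may use estimates that depend on the dimension. Let $\mathcal F$ be the infimum of the affine functions tangent to $\log\det$ at matrices between $\Lambda^{-1}I$ and $\Lambda I$. It is concave and uniformly elliptic. In normal coordinates on a ball of fixed radius, (\ref{MA}) has the form $\mathcal F(Q^t(\partial^2u)Q+Q_0)=f$. Here $Q$ is a fixed smooth field of invertible matrices, and $Q_0$ and $f$ are bounded in $C^\alpha$ by the results of Section 2. The theorems of Evans--Krylov and Caffarelli \cite[Theorems 6.6 and 8.1]{CC} give for such an equation an interior bound $[H]_{\alpha'}\le C$, for some $\alpha'>0$ depending on the dimension, $\Lambda$ and $\alpha$. Hence $k\le Cb^{\alpha'}$.
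\end{proof}

\begin{lemma}\label{polarization}
If $|k|\le Nh^{\alpha/2}$ for all configurations, then $[H]_\alpha\le C(N+1)$.
\end{lemma}

\begin{proof}
Along a unit speed geodesic let $q(s,t)=[s-t,s,s+t]\varphi$. The configurations with $a=b/3$ give $|q(s+t,t)-q(s,t)|\le CNt^\alpha$. Since
\[
4q(s,2t)=q(s-t,t)+2q(s,t)+q(s+t,t),
\]
we also have $|q(s,2t)-q(s,t)|\le CNt^\alpha$. Summing over dyadic scales yields $|q(s,t)-\varphi''(s)/2|\le CNt^\alpha$, and then $|\varphi''(s+t)-\varphi''(s)|\le CNt^\alpha$. Therefore, for all $x\in G$ and $v\in\mathfrak g$,
\begin{equation}\label{taylor}
\big|u(xe^v)-u(x)-\langle\xi_x,v\rangle-\tfrac12\langle H_xv,v\rangle\big|\le CN|v|^{2+\alpha}.
\end{equation}

Let $m,z$ be unit vectors, let $y=xe^{rm}$ and let $z'$ be the parallel transport of $z$ to $y$. Then $ye^{\pm rz'}=xe^{rm/2}e^{\pm rz}e^{rm/2}$. By the Campbell--Hausdorff formula and $|[X,Y]|\le2|X||Y|$, this point is within distance $Cr^3$ of $xe^{rm\pm rz}$ if $r\le c$. We compute $u(ye^{rz'})+u(ye^{-rz'})-2u(y)$ by means of (\ref{taylor}), once at $y$ and once at $x$. Since $|\xi|\le C$, we obtain
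\[
|\langle H_yz',z'\rangle-\langle H_xz,z\rangle|\le CNr^\alpha+Cr .
\]
For $c\le r\le1$ the same bound follows from $\|H\|\le\Lambda$.
\end{proof}

\begin{proposition}\label{holder}
Every solution satisfies $[H]_\alpha\le C$.
\end{proposition}

\begin{proof}
Let $N$ be the supremum of $k\,h^{-\alpha/2}$, which is also the supremum of $|k|\,h^{-\alpha/2}$. By Lemma \ref{polarization} it suffices to show that $N\le C$. We may assume $N>0$, and we take a contact configuration for $(0,\alpha/2)$.

Let $k_1\le\varepsilon$ be a small constant, to be fixed at the end. By Lemma \ref{small} there is $b_1\le1$ such that $k\le k_1$ whenever $b\le b_1$. If $b>b_1$ at the contact, then $N\le Cb_1^{-\alpha}$ by (\ref{size}). So we suppose $b\le b_1$. Then $\delta\le k\le k_1$ and Lemma \ref{contact} applies. Since $k=Nh^{\alpha/2}$, Lemma \ref{polarization} gives
\begin{equation}\label{theta}
\vartheta\le C(k+b^\alpha).
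\end{equation}

Let $W_i=w_0^{-1/2}w_iw_0^{-1/2}$. The eigenvalues of these matrices lie in $[\Lambda^{-2},\Lambda^2]$, and $\|W_i-I\|\le C\vartheta$. Let $z$ be the unit vector in the direction of $w_0^{1/2}m$, and let $\Pi$ be the orthogonal projection onto $z^\perp$. Since $\sum c_i=0$,
\begin{equation}\label{split}
\sum c_i\log\det w_i=\sum c_i\langle(\log W_i)z,z\rangle+\sum c_i\tr(\Pi\log W_i).
\end{equation}

For the first sum, we note that $\|\log W_i-(W_i-I)\|\le C\vartheta^2$ and that $\langle W_iz,z\rangle=\langle w_im,m\rangle/\langle w_0m,m\rangle$. By (iii),
\[
\sum c_i\langle(\log W_i)z,z\rangle\le-c\Gamma k+C\Gamma(k\vartheta+\vartheta^2+b).
\]
For the second sum we use Lemma \ref{matrix} and discard its two nonpositive terms. Then we apply (iv) to $X_i=w_0^{-1/2}Z_i\Pi$. Here $\|X\|\le C$ and $\|X'\|\le C\vartheta$, and $\|I-A_*\|_1\le C$ by Lemma \ref{trace}. Hence
\[
\sum c_i\tr(\Pi\log W_i)\le C\vartheta^2+C\Gamma b .
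\]

We insert both bounds in (\ref{split}) and compare with (i). Dividing by $\Gamma$ and using (\ref{theta}), we arrive at
\[
k\le C(k^2+b^\alpha),
\]
where $C$ does not depend on $k_1$. We fix $k_1\le1/(2C)$. Then $k\le2Cb^\alpha$, and therefore $N=k\,h^{-\alpha/2}$ is bounded by a constant that depends only on $\alpha$ and $L$.
\end{proof}

\end{document}
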